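\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\R{\mathbb R}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\F{\mathscr F}\def\M{\mathscr M}\def\NN{\mathscr N}\def\OO{\mathscr O}
\def\bP{\mathbf P}\def\m{\mathbf m}\def\d{\mathrm d}\def\e{\mathrm e}
\def\vv{\varepsilon}\def\<{\langle}\def\>{\rangle}

\title{\bf The Stochastic Porous Medium Equation in Two Dimensions: Sharp Convergence Rate, Cutoff and Free Field Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the porous medium equation with exponent $r>1$, driven by white noise of unit strength on a square lattice of side $n$, approaches equilibrium. The relaxation time is asymptotic to $\tau_n=c_r\,n^2(\log n)^{-(r-1)/(r+1)}$, where $c_r$ is given by an ordinary differential equation. In total variation there is a cutoff at time $\frac12\tau_n\log\log n$. After rescaling, the invariant measure converges to the Gaussian free field, and the stationary solution converges to the linear stochastic heat equation. The main step is to show that the degeneracy of the equation does not trap small perturbations.
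\end{abstract}

\section{Main Results}

Let $I_n:=\{1,\dots,n-1\}^2$ and let $\Delta_nf(i):=\sum_{|i'-i|=1}(f(i')-f(i))$ be the lattice Laplacian with Dirichlet boundary conditions, that is, with $f=0$ outside $I_n$. Given independent standard Brownian motions $B^i$, we study
\begin{equation}\label{eq}
 \d U_t(i)=\Delta_n\Psi(U_t)(i)\,\d t+\d B^i_t,\qquad i\in I_n .
\end{equation}
We assume that $\Psi\in C^1(\R)$ and that, for some $r>1$ and $\eta>0$,
\begin{equation}\label{hyp}
 \Psi(0)=0,\qquad \Psi'(s)\ge\eta|s|^{r-1},\qquad
 \lim_{|s|\to\infty}\frac{\Psi'(s)}{r|s|^{r-1}}=1 .
\end{equation}
The main example is the degenerate nonlinearity $\Psi(s)=|s|^{r-1}s$. Neither $\Psi$ nor the strength of the noise depends on $n$.

Equation \eqref{eq} belongs to the class treated by Da Prato, R\"ockner, Rozovskii and Wang \cite{DRRW}. By their Theorem 1.1 it has a unique solution, its semigroup $P_t$ has a unique invariant probability measure $\mu_n$, and $P_t$ converges to $\mu_n$ at rate $t^{-1/(r-1)}$, uniformly in the initial value. This rate is optimal in the absence of noise. For non-degenerate noise, Wang \cite{W07,W15} proved Harnack inequalities and exponential convergence, with lower bounds on the rate; see \cite{DGT} for multiplicative noise. These results identify neither the true speed of convergence nor the shape of $\mu_n$. We answer both questions as $n\to\infty$. Dimension two is critical for them: the trace which \cite{DRRW} requires to be finite diverges here like $\log n$.

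The constant in the answers comes from the following profile.

\begin{prp}\label{ode}
There is a unique $D=D(r)>0$ such that the solution of
\begin{equation}\label{prof}
 \varphi''=\frac4{r+1}\,\varphi'\,(r\varphi-y\varphi'),\qquad \varphi(0)=0,\quad\varphi'(0)=D,
\end{equation}
satisfies $\varphi(y)/y^r\to1$ as $y\to\infty$. This solution is smooth and odd on $\R$, and $\varphi'(y)/(1+|y|)^{r-1}$ lies between two positive constants.
\end{prp}

\begin{proof}
Consider first the solution with $\varphi'(0)=1$. It is odd, and $\varphi'>0$. The function $g:=r\varphi-y\varphi'$ satisfies $g(0)=0$ and $g'=\varphi'\,(r-1-\frac4{r+1}yg)$, so $g>0$ for $y>0$. Hence $1\le\varphi'\le r\varphi/y$ for $y>0$, and the solution is global. Moreover $g$ is bounded, because $g'<0$ whenever $y\ge1$ and $g>(r^2-1)/4$. Since $\varphi(y)\ge y$, the function $(\log(\varphi/y^r))'=-g/(y\varphi)$ is integrable at infinity. Thus $\varphi\sim Ay^r$ and $\varphi'\sim rAy^{r-1}$ for some $A\in(0,\infty)$. The solution with initial slope $\beta^2$ is $\beta\varphi(\beta y)$, so $D=A^{-2/(r+1)}$.
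\end{proof}

Put
\[
 K_n:=\Big(\frac{\log n}{2\pi}\Big)^{1/(r+1)},\qquad D_n:=DK_n^{r-1},\qquad
 \tau_n:=\frac{n^2}{2\pi^2D_n}.
\]
We measure the distance to equilibrium by
\[
 w_n(t):=\sup_{z}\sup_{\mathscr L(F)\le1}|P_tF(z)-\mu_n(F)|,\qquad
 d_n(t):=\sup_{z}\sup_{0\le F\le1}|P_tF(z)-\mu_n(F)|.
\]
Here $z$ ranges over $\R^{I_n}$, and $\mathscr L(F)$ is the Lipschitz constant for the norm $n^{-2}\sum_i|z(i)|$. Let $\Delta$ be the Dirichlet Laplacian on $(0,1)^2$, and let $C_0$ be the space of continuous functions on $[0,1]^2$ which vanish on the boundary.

\begin{thm}\label{main}
Assume \eqref{hyp}.
\begin{enumerate}[(1)]
\item For every $\vv\in(0,1)$ there are $C$ and $n_0$ such that
\[
 C^{-1}\e^{-(1+\vv)t}\le K_n^{-1}w_n(t\tau_n)\le C\e^{-(1-\vv)t},\qquad t\ge1,\ n\ge n_0 .
\]
\item There is a cutoff at time $\frac12\tau_n\log\log n$:
\[
 \lim_{n\to\infty}d_n(c\,\tau_n\log\log n)=
 \begin{cases}1,&0<c<1/2,\\ 0,&c>1/2.\end{cases}
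\]
\item Let $U$ be the stationary solution, and for $t\ge0$ and $f\in C_0$ put
\[
 V^n_t(f):=\frac{\sqrt{2D_n}}{n^2}\sum_{i\in I_n}f(i/n)\big(U_{tn^2/D_n}(i)-\EE U_0(i)\big).
\]
The finite-dimensional distributions of $V^n$ converge, with all moments, to those of the centred Gaussian field $V$ with
\[
 \EE\,V_s(f)V_t(g)=\int_{(0,1)^2}f\,(-\Delta)^{-1}\e^{|t-s|\Delta}g\,\d x .
\]
Thus $V_0$ is the Gaussian free field, and $V$ is the stationary solution of $\d V=\Delta V\d t+\sqrt2\,\d W$ with $W$ a cylindrical Brownian motion.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(1)]
\item Under $\mu_n$ the values $U(i)$ are of order $K_n$, and $D_n$ is the effective diffusivity. It diverges with $n$, so the equation is superdiffusive. The constant $D$ depends only on $r$. For instance, it is the same for all $\Psi(s)=\alpha s+|s|^{r-1}s$ with $\alpha\ge0$.
\item Superdiffusive central limit theorems at fixed coupling are known for a particle in a critical random drift \cite{ABK}, for two-dimensional equations of Burgers type \cite{CMT,CKM}, and for the asymmetric exclusion process \cite{Mo}. The last three works concern systems with an explicit Gaussian or product invariant measure. Equation \eqref{eq} is not reversible, and no formula for $\mu_n$ is known. For semilinear heat equations with logarithmically attenuated multiplicative noise, Gaussian fluctuations were proved in \cite{DGr}.
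\item Cutoff is known for convex gradient interfaces in one dimension \cite{CLL} and for the Glauber dynamics of the two-dimensional lattice free field \cite{GG}. In both cases the dynamics is reversible and the mean height obeys a closed linear equation. Neither property holds here.
\item Equation \eqref{prof} is the self-similar form of the flow \eqref{flow} below. This flow corresponds to the one-loop renormalization group computations in the physics literature \cite{AV,BFLR}.
\end{enumerate}
\end{rem}

Section 3 describes $U$ locally, up to errors $o(K_n)$. It uses a martingale indexed by logarithmic scale, an idea we take from Dunlap and Gu \cite{DGu}. Theorem \ref{main} concerns perturbations which are smaller than $K_n$ by a factor $\sqrt{\log n}$ or more, so that description does not reach them. We follow such perturbations by a random walk in the environment $\Psi'(U)$, as is done for gradient Gibbs measures in \cite{NS,GOS}. In our case the jump rates can vanish. The core of the paper is Section 4, which shows that the walk is nevertheless not trapped, wherever it starts. That argument uses the independent noise at each site, and we make no claim about other regularizations of white noise.

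\section{Some preliminaries}

Throughout, $n$ is large, and $c,C$ are positive constants independent of $n$. Let $E:=n^{-1}I_n$, $\m(f):=n^{-2}\sum_{x\in E}f(x)$ and $\<f,g\>:=\m(fg)$. Let $\|\cdot\|_p$ be the norm of $L^p(\m)$, and let $L$ be the operator $n^2\Delta_n$ transported to $E$. The process $X_t(x):=K_n^{-1}U_{tn^2K_n^{1-r}}(nx)$ solves
\begin{equation}\label{X}
 \d X_t=L\Psi_n(X_t)\,\d t+\delta\,\d W_t,\qquad
 \Psi_n(s):=\frac{\Psi(K_ns)}{K_n^r},\qquad \delta^2:=\frac{2\pi}{\log n}.
\end{equation}
Here $W_t(x)=nB^x_t$ with new independent Brownian motions $B^x$, whose filtration is $\F_t$. From now on $P_t$ and $\mu$ refer to \eqref{X}. The time $\tau_n$ becomes $1/\lambda_*$, where $\lambda_*:=2\pi^2D$. By \eqref{hyp},
\begin{gather}
 \Psi_n'(s)\ge\eta|s|^{r-1},\qquad
 \lim_{n\to\infty}\sup_s\frac{|\Psi_n'(s)-r|s|^{r-1}|}{1+|s|^{r-1}}=0,\label{Psin}\\
 (s-s')(\Psi_n(s)-\Psi_n(s'))\ge c(|s|+|s'|)^{r-1}(s-s')^2\ge c|s-s'|^{r+1}.\label{mon}
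\end{gather}

The functions $e_j(x)=2\sin(\pi j_1x_1)\sin(\pi j_2x_2)$, $j\in I_n$, form an orthonormal basis of $L^2(\m)$. We have $-Le_j=\lambda_je_j$ with $\lambda_j=4n^2(\sin^2\frac{\pi j_1}{2n}+\sin^2\frac{\pi j_2}{2n})$. Since $\lambda_j\ge4|j|^2$ and $\lambda_j=\pi^2|j|^2(1+O(|j|^2/n^2))$,
\begin{equation}\label{weyl}
 \sum_{|j|\le R}\lambda_j^{-1}=\frac{\log R}{2\pi}+O(1),\qquad 1\le R\le2n .
\end{equation}
Let $\<f,g\>_H:=\<f,(-L)^{-1}g\>$, and recall that $(-L)^{-1}$ preserves positivity. Since $|e_j|\le2$, expansion in the $e_j$ gives
\begin{equation}\label{norms}
 \|f\|_H^2\le C\log n\,\|f\|_1^2,\qquad \|L^{-1}f\|_2\le C\|f\|_1,\qquad
 \|f\|_H\le C_p\|f\|_p\quad(p>1),
\end{equation}
where the last bound uses the Hausdorff--Young inequality. If $X,X'$ solve \eqref{X} with the same noise, then \eqref{mon} gives, as in \cite{DRRW},
\begin{equation}\label{contr}
\begin{split}
 &\frac{\d}{\d t}\|X_t-X_t'\|_H^2\le-c\|X_t-X'_t\|_{r+1}^{r+1},\\
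 &\|X_t-X'_t\|_H\le\big(\|X_0-X_0'\|_H^{1-r}+ct\big)^{-1/(r-1)} .
\end{split}
\end{equation}
The difference $\Xi=X-X'$ solves $\partial_t\Xi=L(a\,\Xi)$ for some $a\ge0$. Hence the comparison principle holds, and $\|\Xi_t\|_1$ is non-increasing.

\begin{lem}\label{mom}
For $p\ge2$ and $T\ge1$ there is $C$ such that, for large $n$ and every initial value, $\EE\int_1^T\|X_t\|_p^p\,\d t\le C$. If $\|X_0\|_\infty\le1$, the same holds for the integral over $[0,T]$.
\end{lem}

\begin{proof}
Fix $k>p+r+1$. The generator of a symmetric sub-Markov semigroup has maximal $L^k$-regularity \cite{La}. Applying this to the direct sum of the operators $AL$ over all $n$ and all rational $A>0$, we get $C_k\ge1$, independent of $n$ and of $A>0$, with
\begin{equation}\label{maxreg}
 \Big\|\int_0^tAL\e^{(t-s)AL}g_s\,\d s\Big\|_{L^k([0,T]\times E)}\le C_k\|g\|_{L^k([0,T]\times E)} .
\end{equation}
Let $M\ge1$, $A:=rM^{r-1}$ and $F(s):=\Psi_n(M+s)-\Psi_n(M)$. By \eqref{Psin} there are $\beta\in(0,\frac12)$ and $n_0$, independent of $M$, such that $|F'-A|\le A/(2C_k)$ on $[-\beta M,\beta M]$ for $n\ge n_0$. Let $\hat F$ be continuous, equal to $F$ on this interval, and of slope $A$ outside it. Define $Y,\hat Y,\phi$ by
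\[
 \d Y=LF(Y)\d t+\delta\d W,\quad \d\hat Y=L\hat F(\hat Y)\d t+\delta\d W,\quad
 \d\phi=AL\phi\,\d t+\delta\d W,
\]
with $Y_0=(X_0-M)^+$ and $\hat Y_0=\phi_0=0$. Since $-L1\ge0$, comparison gives $X\le M+Y$.

The function $\hat Y-\phi$ is the integral in \eqref{maxreg} for $g=\hat F(\hat Y)/A-\hat Y$, and $|g|\le|\hat Y|/(2C_k)$. So $\|\hat Y\|_{L^k}\le2\|\phi\|_{L^k}$. By \eqref{weyl} the Gaussian variables $\phi_t(x)$ have bounded variance. Hence
\begin{equation}\label{hatY}
 \EE\int_0^T\|\hat Y_t\|_k^k\,\d t\le C .
\end{equation}

Put $\Xi:=Y-\hat Y$. Where $|\hat Y|\le\beta M$, we have $F(\hat Y)=\hat F(\hat Y)$ and $M+\hat Y\ge M/2$. Elsewhere $|F(\hat Y)-\hat F(\hat Y)|+M^r\le C|\hat Y|^r$. So \eqref{mon} and Young's inequality give
\[
 \frac{\d}{\d t}\|\Xi\|_H^2\le-c\|\Xi\|_{r+1}^{r+1}-cM^{r-1}\|\Xi\|_2^2+\rho_t,\qquad
 \rho_t:=C\,\m\big(|\hat Y_t|^{r+1}1_{\{|\hat Y_t|>\beta M\}}\big).
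\]
By \eqref{hatY}, $\EE\int_0^T\rho_t\,\d t\le CM^{r+1-k}$. Every non-negative solution of $h'=-ch^{(r+1)/2}-cM^{r-1}h$ has $h(\frac12)\le C$, and therefore $h(1)\le C\e^{-cM^{r-1}/2}$. By comparison, $\|\Xi_1\|_H^2\le C\e^{-cM^{r-1}/2}+\int_0^1\rho_t\,\d t$. It follows that $\EE\int_1^T\|\Xi_t\|_2^2\,\d t\le CM^{r+1-k}$. Together with \eqref{hatY} this gives
\[
 \EE\int_1^T\m(X_t>3M)\,\d t\le CM^{r+1-k},\qquad M\ge1 .
\]
The same argument applies to $-X$, which proves the first claim. If $\|X_0\|_\infty\le1$, then $\Xi_0=0$ and we can integrate from time $0$.
\end{proof}

\begin{defn}
Put $p_0:=2000r^4$ and $\NN_T(z):=\EE_z\int_0^T\|X_t\|_{p_0}^{p_0}\d t$. A sequence of initial values $z_n$ is \emph{admissible} on $[0,T]$ if $\|z_n\|_H\to0$ and $\sup_n\NN_T(z_n)<\infty$. The index $n$ may run through a subsequence.
\end{defn}

We now introduce the random walk. Put $a_t(x):=\Psi_n'(X_t(x))$ and
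\[
 p(s,y;t,x):=\partial X_t(x)/\partial X_s(y).
\]
As a function of $(t,x)$, this solves $\partial_tp=L(ap)$. It is therefore the transition probability, given $W$, of a \emph{particle} $\xi_t$ which jumps to each of its four neighbours at rate $n^2\alpha_t$, where $\alpha_t:=a_t(\xi_t)$. The particle is stopped at the time $\zeta$ when it reaches the boundary of the square, and we set $\alpha_t:=0$ for $t\ge\zeta$. The pair $(X,\xi)$ is a Markov process, with law $\PP_{z,y}$ when started from $(z,y)$. Both $\xi_t$ and $|\xi_t|^2-4\int_0^t\alpha_u\d u$ are martingales.

A \emph{density at time $s$} is an $\F_s$-measurable function $w\ge0$ on $E$ with $\m(w)\le1$. We may start the particle at time $s$ with conditional law $w\m$ given $W$, placing the missing mass on the boundary. Its density $v_t$ at later times solves $\partial_tv=L(av)$. Differentiating $\|v_t\|_H^2$ and $\|L^{-1}v_t\|_2^2$ and using \eqref{norms}, we obtain
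\begin{equation}\label{energy}
 2\int_s^\infty\m(a_tv_t^2)\,\d t\le\|w\|_H^2\le C\log n,\qquad
 \int_s^\infty\<a_tv_t,v_t\>_H\,\d t\le C .
\end{equation}

Finally, $X_t$ is a $C^1$ function of the Brownian path, with bounded Malliavin derivative $\delta n\,p(u,y;t,x)$. For $G\in C^1(\R^E)$ with polynomially bounded gradient, the Clark--Ocone formula \cite[Section 1.3]{Nu} reads
\begin{equation}\label{CO}
 G(X_t)-\EE[G(X_t)|\F_s]
 =\delta n\sum_y\int_s^t\EE\Big[\sum_x\partial_xG(X_t)\,p(u,y;t,x)\Big|\F_u\Big]\d B^y_u .
\end{equation}
For $F\in C^1(\R)$ with polynomially bounded derivative, put
\[
 \Gamma_F(u,y;t,x):=\EE\big[F'(X_t(x))\,p(u,y;t,x)\big|\F_u\big].
\]
Then, for $s\le t'\le t$ and $x\in E$, It\^o's isometry gives
\begin{equation}\label{bessel}
 \delta^2n^2\,\EE\Big[\int_s^{t'}\sum_y\Gamma_F(u,y;t,x)^2\,\d u\Big|\F_s\Big]
 \le\EE\Big[\EE[F(X_t(x))|\F_{t'}]^2\Big|\F_s\Big].
\end{equation}

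\section{Proof of local equilibrium}

The following proposition is the only place where the value of $D$ is used.

\begin{prp}\label{loc}
\begin{enumerate}[(1)]
\item If $X_0=0$, then $\EE\|X_t\|_H^2\to0$ as $n\to\infty$, for every $t$.
\item If the initial values are admissible on $[0,T]$, then for rational $\theta\in(0,\frac12)$ and $h:=n^{-2\theta}$,
\[
 \limsup_{n\to\infty}\int_h^T\EE\big\|\EE[\Psi_n(X_t)-DX_t\,|\,\F_{t-h}]\big\|_2^2\,\d t\le C\theta^2,
\]
with $C$ independent of $\theta$.
\end{enumerate}
\end{prp}

To prove it we construct an approximate solution and compare it with $X$ in the norm $\|\cdot\|_H$.

\paragraph{a)} A pair of martingales.\\
By \eqref{prof}, the function $\psi(q,y):=q^{r/(r+1)}\varphi(yq^{-1/(r+1)})$ solves
\begin{equation}\label{flow}
 \partial_q\psi=\frac{\partial_y^2\psi}{4\,\partial_y\psi},\qquad \psi(0,y)=|y|^{r-1}y,
\end{equation}
and it is continuous up to $q=0$. By Proposition \ref{ode}, $A(s,y):=\partial_y\psi(1-s,y)$ satisfies
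\begin{equation}\label{Abd}
 c(1-s)^{(r-1)/(r+1)}\le A(s,y)\le C(1+|y|^{r-1}),\qquad 0\le s<1 .
\end{equation}
For a real Brownian motion $\beta$, let
\begin{equation}\label{YZ}
 \d Y_s=(2A(s,Y_s))^{-1/2}\d\beta_s,\qquad \d Z_s=A(s,Y_s)\,\d Y_s,\qquad Y_0=Z_0=0 .
\end{equation}
The quadratic variation of $Y$ on $[0,1]$ is bounded by a constant, so $Y$ and $Z$ are martingales on $[0,1]$ with all moments. By It\^o's formula and \eqref{flow}, $Z_s=\psi(1-s,Y_s)$. In particular $Z_1=|Y_1|^{r-1}Y_1$. For $\theta\le\frac12$ we have $\EE|Y_\theta|^p\le C_p\theta^{p/2}$ and
\[
 |\psi(1-\theta,y)-Dy|\le C(\theta+y^2)(1+|y|)^r .
\]
Hence $\|Z_\theta-DY_\theta\|_{L^2}\le C\theta$.

Replace $A$ by $A^R(s,y):=A(s\wedge(1-R^{-1}),(-R)\vee y\wedge R)$. This function is Lipschitz, takes values in an interval $[a_-,a_+]\subset(0,\infty)$, and still satisfies \eqref{Abd}. The solution of \eqref{YZ} is unchanged up to a stopping time which tends to $1$ as $R\to\infty$. By \eqref{Abd}, the modified solution thus converges to $(Y,Z)$ in every $L^p$. For fixed $R$, the Euler scheme converges in every $L^p$ as well. With $N$ steps, $A_k:=A^R((k-1)/N,\cdot)$ and independent centred Gaussian variables $g_k$ of variance $1/N$, it reads
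\begin{equation}\label{euler}
 y_k=y_{k-1}+\frac{g_k}{\sqrt{2A_k(y_{k-1})}},\qquad
 z_k=z_{k-1}+A_k(y_{k-1})(y_k-y_{k-1}),
\end{equation}
with $y_0=z_0=0$. Given $\vv\in(0,1)$ and $\theta$, we can therefore fix $R$ and $N$, with $\theta N\in\N$, such that
\begin{equation}\label{chain}
 \big\|z_N-|y_N|^{r-1}y_N\big\|_{L^2}\le\vv,\qquad
 \|z_{\theta N}-Dy_{\theta N}\|_{L^2}\le C\theta,\qquad \|y_N\|_{L^{p_0}}\le C .
\end{equation}
Here $C$ is independent of $\vv$ and $\theta$. Constants written $C'$ may depend on $R$ and $N$.

\paragraph{b)} Realization of the scheme by the noise.\\
For $1\le k\le N$ put $M_k:=\lfloor n^{(k-1)/N}\log n\rfloor$ and
\[
 J_k:=\{j\in I_n:\ M_k\log n\le|j|\le\tfrac12n^{k/N}\}.
\]
These sets are disjoint. Let $\Pi_k$ be the orthogonal projection onto the span of $\{e_j:j\in J_k\}$. By \eqref{weyl},
\begin{equation}\label{blocks}
 \delta^2\sum_{j\in J_k}\lambda_j^{-1}\to\frac1N,\qquad
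 \delta^2\sum_{j\notin J_1\cup\dots\cup J_N}\lambda_j^{-1}\to0 .
\end{equation}
The functions $q_k:=\delta^2\sum_{j\in J_k}\lambda_j^{-1}e_j^2$ are uniformly bounded, and $\|q_k-1/N\|_2\to0$. Indeed, under the uniform law on $\{0,\frac1n,\dots,\frac{n-1}n\}^2$ the functions $e_j^2$, $j\in J_k$, have mean one, and two of them are uncorrelated unless $j_1=j_1'$ or $j_2=j_2'$. So the variance of $q_k$ is at most $C\delta^4\sum_j\lambda_j^{-1}\le C\delta^2$.

Extend $W$ to negative times. For $b\in[a_-,a_+]$ define the stationary Gaussian field
\[
 \phi_k(b;t,\cdot):=\delta\int_{-\infty}^t\e^{b(t-s)L}\Pi_k\,\d W_s .
\]
It is smooth in $b$, and fields with different $k$ are independent. Computing mode by mode gives $\EE\,\phi_k(b;t,x)\phi_k(b';t,x)=q_k(x)/(b+b')$ and
\begin{equation}\label{incr}
 \EE|\phi_k(b;t,x)-\phi_k(b';t',x')|^2\le C'|b-b'|^2+C'n^{2k/N}\big(|t-t'|+|x-x'|^2\big).
\end{equation}
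Define fields $Y^k,Z^k$ pointwise in $(t,x)$ by $Y^0=Z^0=0$ and
\[
 Y^k:=Y^{k-1}+\phi_k(A_k(Y^{k-1})),\qquad
 Z^k:=Z^{k-1}+A_k(Y^{k-1})(Y^k-Y^{k-1}).
\]
At each $(t,x)$ they have the law of \eqref{euler} with $g_k$ of variance $q_k(x)$. Hence \eqref{chain} holds for $(Y^k,Z^k)$, with each norm replaced by the upper limit as $n\to\infty$ of the norm in $L^p(\PP\times\m)$. Moreover, by \eqref{incr}, independence and induction,
\begin{equation}\label{slow}
 \EE|Y^k(t,x)-Y^k(t',x')|^2\le C'n^{2k/N}\big(|t-t'|+|x-x'|^2\big).
\end{equation}

\paragraph{c)} The approximate solution.\\
Let $(\chi_i)$ be the piecewise linear partition of unity associated with a finite grid $(b_i)$ of $[a_-,a_+]$. We smooth the field $\chi_i(A_k(Y^{k-1}))$ as follows. Average it over the preceding time interval of length $M_k^{-2}$. Extend it from the closed square to $(n^{-1}\Z/2\Z)^2$, evenly in each coordinate. Then convolve it with the product Fej\'er kernel of degree $M_k$, normalized to have sum one.

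The result $f_{ki}$ is adapted, and it is a cosine polynomial of degree at most $M_k$ in each of $\pi x_1,\pi x_2$. We have $0\le f_{ki}\le1$, $\sum_if_{ki}=1$ and $|\partial_tf_{ki}|\le M_k^2$. Bernstein's inequality gives $|\nabla^lf_{ki}|\le CM_k^l$ for $l=1,2$. Since $M_k/n^{(k-1)/N}\to\infty$, \eqref{slow} shows that $f_{ki}-\chi_i(A_k(Y^{k-1}))\to0$ in probability, uniformly in $(t,x)$. Put
\[
 \tilde X:=\sum_{k,i}f_{ki}\,\phi_k(b_i),\qquad \tilde Z:=\sum_{k,i}b_if_{ki}\,\phi_k(b_i).
\]
By \eqref{incr} and Gaussianity, we can fix the grid so fine that
\begin{equation}\label{close}
 \limsup_{n\to\infty}\big(\|\tilde X-Y^N\|_{L^{p_0}(\PP\times\m)}+\|\tilde Z-Z^N\|_{L^{p_0}(\PP\times\m)}\big)\le\vv .
\end{equation}
With \eqref{chain} and \eqref{Psin}, this gives
\begin{equation}\label{const}
 \limsup_{n\to\infty}\|\Psi_n(\tilde X)-\tilde Z\|_{L^2(\PP\times\m)}\le C\vv .
\end{equation}

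Because $\sum_if_{ki}=1$, we have
\[
 \d\tilde X=L\Big(\tilde Z+\sum_{k,i}L^{-1}\rho_{ki}\Big)\d t+\delta\sum_k\Pi_k\,\d W,\qquad
 \rho_{ki}:=b_i\big(fL\phi-L(f\phi)\big)+\phi\,\partial_tf,
\]
where $f=f_{ki}$ and $\phi=\phi_k(b_i)$. Both $f\phi$ and $\rho_{ki}$ lie in the span of the $e_j$ with $|j|\ge\frac12M_k\log n$. In particular $\EE\|\tilde X_t\|_H^2\to0$. For $g$ in this span, the discrete product rule gives
\begin{align*}
 |\<\rho_{ki},g\>|&=\big|\big\<\phi,\ b_i(L(fg)-fLg)+g\,\partial_tf\big\>\big|\\
 &\le C'\|\phi\|_2\big(M_k^2\|g\|_2+M_k\|(-L)^{1/2}g\|_2\big)
 \le\frac{C'}{\log n}\|\phi\|_2\|Lg\|_2 .
\end{align*}
Hence $\EE\|L^{-1}\rho_{ki}\|_2^2\to0$.

\paragraph{d)} Comparison.\\
Suppose $\|X_0\|_H\to0$, and apply It\^o's formula to $\|X_t-\tilde X_t\|_H^2$. The It\^o correction tends to zero by \eqref{blocks}. By \eqref{mon}, \eqref{const} and Young's inequality,
\[
 \limsup_{n\to\infty}\Big(\sup_{t\le T}\EE\|X_t-\tilde X_t\|_H^2
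 +\EE\int_0^T\|X_t-\tilde X_t\|_{r+1}^{r+1}\d t\Big)\le C\vv^{(r+1)/r}.
\]
Since $\vv$ is arbitrary, (1) follows.

In the setting of (2), $X$ and $\tilde X$ are bounded in $L^{p_0}(\d t\times\PP\times\m)$ for large $n$, by a constant independent of $\vv$. By interpolation, $X-\tilde X$ has norm at most $C\vv^c+o(1)$ in $L^{2r}$. So, by \eqref{close} and \eqref{const}, $\Psi_n(X)-DX$ is within $C\vv^c+o(1)$ in $L^2$ of
\[
 Z^N-DY^N=\big(Z^{\theta N}-DY^{\theta N}\big)
 +\sum_{k>\theta N}\big(A_k(Y^{k-1})-D\big)\phi_k(A_k(Y^{k-1})).
\]
The first term has norm at most $C\theta+o(1)$. Consider the $k$th term of the sum at time $t$. Condition it on all the noise up to time $t-h$ and on the whole of $\Pi_1W,\dots,\Pi_{k-1}W$. The $L^2$ norm of the result is at most $C'\max_{j\in J_k}\e^{-a_-\lambda_jh}$. This tends to zero, because $|j|\ge n^\theta\log n$ on $J_k$. Letting $\vv\to0$ proves (2). \qed

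\section{Proof of convergence of the particle}

Put $\kappa:=1/(5r)$. We first show that the particle spends little time at sites where its jump rate is small. The idea is that \eqref{bessel} makes small values of $X_t(\xi_t)$ unlikely, unless the particle has recently been much slower than its average over a longer period. We then iterate over shorter and shorter periods to exclude that possibility too.

\begin{lem}\label{trap}
Let $T\ge1$, and start the particle at a time $s\le T$ with any density. Put $\M:=1+\EE\int_s^T\alpha_t^{1/\kappa}\d t$. For large $n$ and all $b\in(0,1]$,
\[
 \int_s^T\PP(\zeta>t,\ \alpha_t\le b)\,\d t\le C\big(\M\,b^{\kappa^2}+n^{-\kappa/2}\big),
\]
where $C$ depends only on $r,\eta,T$.
\end{lem}

\begin{proof}
Let $\bP$ be the measure $1_{\{s<t<\zeta\wedge T\}}\,\d t\,\d\PP$. An event which involves the path back to time $t-h$ is understood to include the condition $t-h\ge s$. For $h\le1$ put
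\[
 A_h(t):=\frac1h\int_{t-h}^t\alpha_u\,\d u,\quad
 Q_h(t):=\frac1h\int_{t-2h}^{t-h}\sqrt{\alpha_u}\,\d u,\quad
 O_h(t):=\sup_{t-h\le u\le t}|\xi_t-\xi_u|^2 .
\]

\noindent{\bf a)} Three elementary bounds. For $b,\sigma,M>0$ and $4h\le\ell\le1$,
\begin{gather}
 \bP\big(A_h(t)\le b,\ O_h(t)>\sigma h\big)\le\frac{Cb}\sigma,\qquad
 \bP\big(O_h(t)>\sigma h\big)\le\frac{C\M}\sigma,\label{e1}\\
 \bP\big(A_\ell(t)\le b,\ \alpha_t\vee A_{2h}(t)>Mb\big)\le\frac CM,\label{e2}\\
 \bP\Big(A_h(t-h)>b,\ Q_h(t)<\frac b{2\sqrt M}\Big)\le\frac{2\M M^{1-1/\kappa}}b .\label{e3}
\end{gather}
Both bounds in \eqref{e1} follow from Doob's inequality; for the first one, stop $\xi$ when $\int_{t-h}^\cdot\alpha$ exceeds $bh$. For \eqref{e2}, cover $[s,T]$ by $C/\ell$ closed intervals of length $\ell/2$. In such an interval let $t^*$ be the last point with $A_\ell(t^*)\le b$, if there is one. The integrals of $\alpha$ and of $A_{2h}$ over $[t^*-\ell/2,t^*]$ are at most $b\ell$, so this interval contributes at most $2\ell/M$. Finally, \eqref{e3} follows from $\alpha\le\sqrt M\sqrt\alpha+M^{1-1/\kappa}\alpha^{1/\kappa}$ and Markov's inequality.

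\medskip\noindent{\bf b)} The main estimate. For $j\ge0$ put $\theta_j:=\kappa(j+1)/(j+2)$ and $\vartheta_j:=(\theta_{j+1}-\theta_j)/2$. Define probability measures
\[
 \nu_j(\d h):=\frac{\d h}{\vartheta_j\,h\log n}\quad\text{on }
 [n^{-\theta_j-\vartheta_j},n^{-\theta_j}]\subset[n^{-\kappa},n^{-\kappa/2}].
\]
Let $\bP_j:=\bP\times\nu_j(\d\ell)\times\nu_{j+1}(\d h)$. We only use $j=O(\log\log n)$, and then $4h\le\ell$ for large $n$. We claim that for $b,\beta>0$ and $\sigma\ge n^{\kappa-2}$,
\begin{equation}\label{key}
 \bP_j\big(\alpha_t\le b,\ O_{2h}(t)\le\sigma h,\ O_\ell(t)\le\sigma\ell,\ Q_h(t)\ge\beta\big)
 \le C(j+1)^2\,\frac{\sigma\,b^{1/(r-1)}}\beta .
\end{equation}

Let $\rho:=(b/\eta)^{1/(r-1)}$. Choose $F$ with bounded continuous derivative, $F'\ge1_{[-\rho,\rho]}$ and $|F|\le2\rho$. Let $G$ be the event that $\zeta>t$ and that the first three conditions in \eqref{key} hold. By \eqref{Psin}, $F'(X_t(\xi_t))\ge1$ on $G$. For $o\in E$ let $\pi_{s'}(o):=\PP(\xi_{s'}=o\,|\,W)$, which is $\F_{s'}$-measurable. For $u\in[t-2h,t-h]$, sum over the positions of the particle at times $t-\ell$, $u$ and $t$, and condition on $\F_u$. This gives
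\[
 \EE[\sqrt{\alpha_u}\,1_G]\le\EE\sum_{o,y,x}\pi_{t-\ell}(o)\,p(t-\ell,o;u,y)\sqrt{a_u(y)}\;\Gamma_F(u,y;t,x),
\]
where the sum is restricted to $|x-y|^2\le\sigma h$ and $|x-o|^2\le\sigma\ell$. Since $\sigma h\ge n^{-2}$, these two balls contain at most $Cn^2\sigma h$ and $Cn^2\sigma\ell$ points $x$. By the Cauchy--Schwarz inequality,
\[
 \EE[\sqrt{\alpha_u}\,1_G]\le C\big(\sigma h\,\mathscr E(t-\ell,u)\big)^{1/2}\chi_{t,\ell}(u)^{1/2},
\]
where
\begin{align*}
 \mathscr E(s',u)&:=\EE\sum_o\pi_{s'}(o)\,n^2\sum_ya_u(y)\,p(s',o;u,y)^2,\\
 \chi_{t,\ell}(u)&:=\EE\sum_o\pi_{t-\ell}(o)\sum_{x:\,|x-o|^2\le\sigma\ell}\ \sum_y\Gamma_F(u,y;t,x)^2 .
\end{align*}
Apply \eqref{energy} to the density $n^2p(s',o;\cdot,\cdot)$, and apply \eqref{bessel} conditionally on $\F_{t-\ell}$. We get
\begin{equation}\label{two}
 \int_{s'}^\infty\mathscr E(s',u)\,\d u\le C\log n,\qquad
 \int_{t-\ell}^t\chi_{t,\ell}(u)\,\d u\le C\sigma\ell\rho^2\log n .
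\end{equation}

Write $\int^*$ for integration with respect to $1_{\{s+\ell\le t\le T\}}\d t\,\nu_j(\d\ell)\nu_{j+1}(\d h)$. A second use of the Cauchy--Schwarz inequality gives
\[
 \int^*\EE[Q_h(t)1_G]\le C\sqrt\sigma
 \Big(\int^*\frac\ell h\int_{t-2h}^{t-h}\mathscr E(t-\ell,u)\,\d u\Big)^{\frac12}
 \Big(\int^*\frac1\ell\int_{t-2h}^{t-h}\chi_{t,\ell}(u)\,\d u\Big)^{\frac12}.
\]
In the first bracket, keep $h$, $t-\ell$ and $t-u$ fixed and integrate over $\ell$ first. Since $\ell\,\nu_j(\d\ell)=\d\ell/(\vartheta_j\log n)$, \eqref{two} bounds this bracket by $C/\vartheta_j$. In the second bracket, integrate over $h$ first. For given $t-u$, the set of $h$ with $h\le t-u\le2h$ has $\nu_{j+1}$-measure at most $1/(\vartheta_{j+1}\log n)$. So \eqref{two} bounds this bracket by $C\sigma\rho^2/\vartheta_{j+1}$. Both logarithms have cancelled, and Markov's inequality gives \eqref{key}.

\medskip\noindent{\bf c)} Iteration. Put $m_j(b):=\int\bP(A_\ell(t)\le b)\,\nu_j(\d\ell)$. We claim that
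\begin{equation}\label{rec}
 m_j(b)\le m_{j+1}(b^{1+\kappa})+C\M(j+1)^2b^\kappa,\qquad n^{-2}\le b\le1 .
\end{equation}
By a shift in time, $\bP_j(A_h(t-h)\le b^{1+\kappa})\le m_{j+1}(b^{1+\kappa})$. Consider the remaining part of $\{A_\ell(t)\le b\}$. Outside a set of measure $C\M b^\kappa$, the following hold on it:
\begin{itemize}
\item $\alpha_t\vee A_{2h}(t)\le b^{1-\kappa}$, by \eqref{e2};
\item $O_{2h}(t)\le\sigma h$ and $O_\ell(t)\le\sigma\ell$ with $\sigma:=b^{1-2\kappa}\ge n^{\kappa-2}$, by \eqref{e1};
\item $Q_h(t)\ge\frac12b^{1+2\kappa}$, by \eqref{e3} at level $b^{1+\kappa}$ with $M=b^{-2\kappa}$.
\end{itemize}
By \eqref{key}, the set where all three hold has measure at most $C(j+1)^2b^{(1-\kappa)/(r-1)-4\kappa}$. Since $(1-\kappa)/(r-1)\ge5\kappa$, this proves \eqref{rec}.

To end the iteration we show that
\begin{equation}\label{end}
 m_j(n^{-2})\le Cn^{-\kappa/2}.
\end{equation}
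The total jump rate is $4n^2\alpha$. So the probability that $A_\ell(t)\le n^{-2}$ and that the particle jumps during $[t-\ell,t]$ is at most $4\ell\le4n^{-\kappa/2}$. By \eqref{e2} we may also assume $\alpha_t\le1$. Take $F$ as in b) with $b=1$. For every $u\in[t-\ell,t]$,
\[
 \PP\big(\zeta>t,\ \alpha_t\le1,\ \text{no jump in }[t-\ell,t]\big)
 \le\EE\sum_o\pi_{t-\ell}(o)\,\Gamma_F(u,o;t,o).
\]
Averaging over $u$ and using \eqref{bessel} bounds this by $C/(\delta n\sqrt\ell)\le Cn^{-1/2}$. This proves \eqref{end}.

For $b\le\frac12$, the sequence $b^{(1+\kappa)^i}$ falls below $n^{-2}$ after $O(\log\log n)$ steps. Iterating \eqref{rec} from $j=1$ and using \eqref{end}, we obtain
\begin{equation}\label{m1}
 m_1(b)\le C(\M b^\kappa+n^{-\kappa/2}).
\end{equation}
For $b\in(\frac12,1]$ this bound is trivial.

\medskip\noindent{\bf d)} Conclusion. Put $b_1:=b^{1/(4r)}$ and work under $\bP_0$. Use \eqref{m1} at level $b_1$, then \eqref{e3} with $M=b_1^{-2}$, and the second bound in \eqref{e1}. Outside a set of measure $C(\M b_1^\kappa+n^{-\kappa/2})$ we then have
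\[
 t-\ell\ge s,\qquad Q_h(t)\ge b_1^2/2,\qquad O_{2h}(t)\le h/b_1,\qquad O_\ell(t)\le\ell/b_1 .
\]
By \eqref{key}, the part of $\{\alpha_t\le b\}$ where these hold has measure at most $Cb_1^{-3}b^{1/(r-1)}\le Cb_1$. Since $b_1^\kappa\le b^{\kappa^2}$, the lemma follows.
\end{proof}

A point mass can have squared $H$-norm of order $\log n$. The next lemma reduces this to a constant, in a short time and with a small loss of mass.

\begin{lem}\label{spread}
Given $T\ge1$, $R<\infty$ and $\vv\in(0,1)$, there is $\Lambda_0$ such that the following holds for large $n$. Let $\NN_T(X_0)\le R$, and let $v_t$ be the density of the particle started at time $0$ from $y\in E$. Then there are a deterministic $s\le\vv$ and a density $w\le v_s$ at time $s$ such that
\[
 \EE\|w\|_H^2\le\Lambda_0,\qquad \EE\,\m(v_s-w)\le\vv,\qquad
 |\EE\,\m(fw)-f(y)|\le\vv(\|f\|_\infty+\|Lf\|_\infty)
\]
for all $f:E\to\R$. For the particle started at time $s$ with density $w$, the quantity $\M$ is bounded in terms of $T,R,\vv$.
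\end{lem}

\begin{proof}
Put $\omega:=\kappa^2/16$ and $k:=8/\kappa^3$, so that $2kr=p_0$. Start the particle at some time $s$ with a density $w$ such that $\EE\|w\|_H^2\le\Lambda$, where $1\le\Lambda\le(\log n)^2$. Call its density $v'_t$. By \eqref{energy},
\[
 \EE\int_s^T\alpha_t^k\,\d t=\EE\int_s^T\m(a_t^kv'_t)\,\d t
 \le\Lambda^{1/2}\Big(\EE\int_0^T\m(a_t^{2k-1})\,\d t\Big)^{1/2}\le C\Lambda^{1/2}.
\]
H\"older's inequality then gives $\M\le C\Lambda^\omega$. Let $b:=\Lambda^{-1/4}$. Since $(-L)^{-1}$ preserves positivity, $\|v'1_{\{a>b\}}\|_H^2\le b^{-1}\<av',v'\>_H$. So Lemma \ref{trap} and \eqref{energy} give
\[
 \int_s^T\EE\,\m(v'_t1_{\{a_t\le b\}})\,\d t\le C\Lambda^{-3\omega},\qquad
 \int_s^T\EE\|v'_t1_{\{a_t>b\}}\|_H^2\,\d t\le C\Lambda^{1/4}.
\]
If $s+\Lambda^{-2\omega}\le T$, there is therefore $s'\in[s,s+\Lambda^{-2\omega}]$ such that $w':=v'_{s'}1_{\{a_{s'}>b\}}$ satisfies
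\[
 \EE\,\m(v'_{s'}-w')\le C\Lambda^{-\omega},\qquad
 \EE\|w'\|_H^2\le C\Lambda^{1/4+2\omega}.
\]
The last bound is at most $\Lambda^{1/2}$ if $\Lambda>\Lambda_0$ and $\Lambda_0$ is large. Moreover, $\EE\int_s^{s'}\alpha_t\,\d t\le C(\Lambda^{-2\omega}\M)^{1/2}\le C\Lambda^{-\omega/2}$. Since $\partial_t\m(fv')=\m(av'Lf)$, it follows that
\[
 |\EE\,\m(fw')-\EE\,\m(fw)|\le C\Lambda^{-\omega/2}(\|f\|_\infty+\|Lf\|_\infty).
\]

By \eqref{norms} we may begin with the point mass at $y$ and $\Lambda=(\log n)^2$. Repeat the step $(s,w,\Lambda)\mapsto(s',w',\Lambda^{1/2})$ until $\Lambda\le\Lambda_0$. The sum of $\Lambda^{-\omega/2}$ over all steps is at most $C\Lambda_0^{-\omega/2}$. Up to a constant, this sum bounds the total time, the total discarded mass and the total error. It remains to take $\Lambda_0$ large.
\end{proof}

\begin{prp}\label{inv}
Let $T\ge2$ and let $z_n$ be admissible on $[0,T]$. For $t\in(0,T]$ and $f\in C_0$,
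\begin{equation}\label{conv}
 \lim_{n\to\infty}\sup_{y\in E}\big|\EE_{z_n,y}f(\xi_t)-\e^{tD\Delta}f(y)\big|=0 .
\end{equation}
Moreover, for a constant $C_*$ depending only on $r$,
\begin{equation}\label{surv}
 \limsup_{n\to\infty}\sup_{y\in E}\PP_{z_n,y}(\zeta>T)\le C_*\e^{-\lambda_*T}.
\end{equation}
\end{prp}

\begin{proof}
Take any points $y_n\in E$ and a small $\vv>0$. Consider the particle started at time $s$ with the density $w$ from Lemma \ref{spread}, and let $v_t$ now denote its density. Both $\M$ and $\EE\int_s^T\alpha_t^2\d t$ are bounded in $n$. With $\bP$ as before, Lemma \ref{trap} and \eqref{energy} give
\[
 \bP(v_t(\xi_t)>M)\le\bP(\alpha_t\le b)+\frac1{bM}\,\EE\int_s^T\m(a_tv_t^2)\,\d t
 \le C\big(b^{\kappa^2}+n^{-\kappa/2}\big)+\frac{\Lambda_0}{bM}.
\]
Hence
\begin{equation}\label{UI}
 \lim_{M\to\infty}\limsup_{n\to\infty}\bP(v_t(\xi_t)>M)=0 .
\end{equation}

Fix $j\in\N^2$. We claim that
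\begin{equation}\label{BG}
 \lim_{n\to\infty}\int_s^T\big|\EE[(\alpha_t-D)e_j(\xi_t)]\big|\,\d t=0 .
\end{equation}
Let $M\ge1$, let $\theta\in(0,\frac12)$ be rational, and let $h\in[n^{-2\theta},n^{-\theta}]$. The times $t<s+h$ contribute $o(1)$. For the other times put $u:=t-h$ and
\[
 G:=\{\zeta>t,\ v_u(\xi_u)\le M,\ |\xi_t-\xi_u|^2\le Mh\}.
\]
Recall that $e_j(\xi_t)=0$ if $\zeta\le t$. By \eqref{UI}, \eqref{e1} and the Cauchy--Schwarz inequality, the complement of $G$ contributes at most $\vv_M+o(1)$. Here $\vv_M$ does not depend on $h$ or $\theta$, and $\vv_M\to0$ as $M\to\infty$. On $G$ we may replace $e_j(\xi_t)$ by $e_j(\xi_u)$, with an error $o(1)$. With $F(z):=\Psi_n(z)-Dz$, conditioning on $\F_u$ gives
\begin{align*}
 \big|\EE[(\alpha_t-D)e_j(\xi_u)1_G]\big|
 &\le\frac{2M}{n^2}\sum_{|x-y|^2\le Mh}\EE|\Gamma_F(u,y;t,x)|\\
 &\le CM^{3/2}\Big(h\sum_{x,y}\EE\,\Gamma_F(t-h,y;t,x)^2\Big)^{1/2}.
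\end{align*}
Integrate in $t$, and average over $h$ with the probability measure $\d h/(\theta h\log n)$. By \eqref{bessel} with $t'=t-n^{-2\theta}$ and Proposition \ref{loc}(2), the result is at most
\[
 CM^{3/2}\Big(\frac{\theta^2+o(1)}{\theta\,\delta^2\log n}\Big)^{1/2}\le CM^{3/2}\theta^{1/2}+o(1).
\]
Letting $n\to\infty$, then $\theta\to0$, and then $M\to\infty$ proves \eqref{BG}.

Now $\frac{\d}{\d t}\EE e_j(\xi_t)=-\lambda_j\EE[\alpha_te_j(\xi_t)]$ and $\lambda_j\to\pi^2|j|^2$. So \eqref{BG} gives
\[
 \EE e_j(\xi_t)=\e^{-D\pi^2|j|^2(t-s)}\,\EE\,\m(e_jw)+o(1).
\]
By Lemma \ref{spread}, the difference in \eqref{conv} for $f=e_j$ and $y=y_n$ is therefore at most $C_j\vv+o(1)$, with $C_j$ independent of $\vv$. This proves \eqref{conv} for $f=e_j$. The general case follows because the span of the $e_j$ is dense in $C_0$.

For \eqref{surv}, let $f\in C_0$ with $0\le f\le1$. Splitting the density $v_t$ at level $M$ gives
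\[
 \PP_{z_n,y_n}(\zeta>T)\le\vv+\int_{T-1}^T\EE_{z_n,y_n}f(\xi_t)\,\d t+M\,\m(1-f)+\bP(v_t(\xi_t)>M).
\]
Use \eqref{conv} and the bound $\|\e^{tD\Delta}f\|_\infty\le C\e^{-\lambda_*t}$. Then let $f\uparrow1$ on the open square, $M\to\infty$ and $\vv\to0$, in this order.
\end{proof}

\section{Proof of Theorem \ref{main}}

\paragraph{a)} Uniformity in the initial value.\\
Fix $T\ge2$. By Lemma \ref{mom} and the Markov property, there is $C_T$ such that for large $n$
\begin{equation}\label{ret1}
 \sup_{z,\ t\ge1}\PP_z(\NN_T(X_t)>R)\le C_T/R,\qquad
 \sup_{\|z\|_\infty\le1}\NN_T(z)\le C_T .
\end{equation}
Compare $X$ with the solution started from $0$. By \eqref{contr} and Proposition \ref{loc}(1), for each fixed $t$,
\begin{equation}\label{ret2}
 \|X_t\|_H\le\big(\|X_0\|_H^{1-r}+ct\big)^{-1/(r-1)}+o(1),
\end{equation}
where $o(1)$ does not depend on $X_0$ and tends to zero in probability. Put
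\[
 \OO(\rho,R):=\{z:\ \|z\|_H\le\rho,\ \NN_T(z)\le R\}.
\]
Proposition \ref{inv} holds for every admissible sequence, along any subsequence. Hence, for fixed $R$, its conclusions hold uniformly over $z\in\OO(\rho,R)$ in the limit $n\to\infty$ followed by $\rho\to0$.

\paragraph{b)} The upper bound in (1).\\
The function $S(t):=\sup_{z,y}\PP_{z,y}(\zeta>t)$ is non-increasing and submultiplicative. Apply the Markov property at time $1$, together with \eqref{ret1}, \eqref{ret2} and \eqref{surv}. Choosing first $R$ large and then $\rho$ small, we get for large $n$
\[
 \sup_{\|z\|_H\le\rho,\ y\in E}\PP_{z,y}(\zeta>T+1)\le2C_*\e^{-\lambda_*T}.
\]
By \eqref{ret2} there is $t_0$ such that $\sup_z\PP_z(\|X_t\|_H>\rho)\to0$ for each $t\ge t_0$. Therefore
\[
 \limsup_{n\to\infty}S(t_0+k(T+1))\le(2C_*\e^{-\lambda_*T})^k,\qquad k\ge1 .
\]
Let $\gamma\in(0,1)$. Take $T$ large, then $k$ large, and use submultiplicativity. This yields, for large $n$,
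\begin{equation}\label{S}
 S(t)\le C_\gamma\,\e^{-(1-\gamma)\lambda_*t},\qquad t\ge0 .
\end{equation}

Differentiating along the segment between two initial values gives $\EE\|X_t-X'_t\|_1\le S(t)\|X_0-X'_0\|_1$. Also, $\|X_t-X_t'\|_1$ is non-increasing, so \eqref{contr} shows that it is at most $C$ at time $1/\lambda_*$, whatever the initial values. Thus
\begin{equation}\label{L1}
 \EE\|X_t-X'_t\|_1\le C_\gamma\,\e^{-(1-\gamma)\lambda_*t},\qquad t\ge1/\lambda_* .
\end{equation}
Integrating over $X_0'$ with respect to $\mu$ proves the upper bound.

\paragraph{c)} The lower bound in (1).\\
Let $Q:=[\frac14,\frac34]^2$, and fix $f\in C_0$ with $0\le f\le1_Q$ and $f\not\equiv0$. There is $c_0>0$ such that $\e^{TD\Delta}f\ge3c_0\e^{-\lambda_*T}$ on $Q$ for all $T\ge2$. Given $\gamma$, choose $T$ with $c_0\ge\e^{-\gamma\lambda_*T}$. Then choose $R\ge C_T$ with $C_T/R<c_0\e^{-\lambda_*T}$.

By a) there is $\rho\in(0,1]$ such that, for large $n$ and all $z\in\OO:=\OO(\rho,R)$ and $y\in Q\cap E$,
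\[
 \PP_{z,y}(\xi_T\in Q)\ge2c_0\e^{-\lambda_*T},\qquad \PP_z(X_T\notin\OO)\le c_0\e^{-\lambda_*T}.
\]
The second bound uses that the first term in \eqref{ret2} is at most $(\rho^{1-r}+cT)^{-1/(r-1)}<\rho$. By the Markov property, $\PP_{z,y}(\xi_{kT}\in Q)\ge\e^{-(1+\gamma)\lambda_*kT}$ for all $k\ge1$.

By \eqref{ret1}, the constant functions with values in $[0,\rho]$ belong to $\OO$. The function $e_*:=e_{(1,1)}$ satisfies $e_*\ge1_Q$. So for $t\in T\N$,
\begin{equation}\label{gap}
 \EE_\rho\<e_*,X_t\>-\EE_0\<e_*,X_t\>
 =\int_0^\rho\!\int_E\EE_{u,y}\,e_*(\xi_t)\,\m(\d y)\,\d u\ge c_\gamma\,\e^{-(1+\gamma)\lambda_*t}.
\end{equation}
The functional $\<e_*,\cdot\>$ is $2$-Lipschitz for $\|\cdot\|_1$, and $w_n$ is non-increasing. This completes the proof of (1).

\paragraph{d)} Proof of (3).\\
For $f\in C_0$ put $g_{u,t}(y):=\EE_{X_u,y}f(\xi_{t-u})$. By \eqref{CO} and \eqref{S},
\begin{equation}\label{rep}
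 \<f,X_t\>-\EE[\<f,X_t\>|\F_s]=\delta\int_s^t\<g_{u,t},\d W_u\>,\qquad
 |g_{u,t}|\le C\|f\|_\infty\e^{-\lambda_*(t-u)/2}.
\end{equation}
Let $X$ be stationary and indexed by $t\in\R$. By \eqref{L1}, the conditional expectation tends to the mean as $s\to-\infty$. So \eqref{rep} also holds with $s=-\infty$ and with the mean in place of the conditional expectation.

By invariance, \eqref{ret1} and \eqref{ret2}, we have $\limsup_n\mu(\OO(\rho,R)^c)\le C_T/R$ for every $\rho>0$. Hence a) shows that $\|g_{u,t}-\e^{(t-u)D\Delta}f\|_\infty\to0$ in probability, for each $u<t$. By It\^o's isometry and dominated convergence,
\[
 \delta^{-1}\big(\<f,X_t\>-\EE\<f,X_t\>\big)-\int_{-\infty}^t\<\e^{(t-u)D\Delta}f,\d W_u\>\longrightarrow0
 \quad\text{in }L^2(\PP).
\]
The Wiener integrals are jointly Gaussian. The covariance of those for $(t,f)$ and $(t',f')$ converges to
\[
 \frac1{2D}\int_{(0,1)^2}f\,(-\Delta)^{-1}\e^{|t-t'|D\Delta}f'\,\d x .
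\]
Since $V^n_t(f)=\sqrt{2D}\,\delta^{-1}(\<f,X_{t/D}\>-\EE\<f,X_0\>)$, this gives the convergence in law. The bound in \eqref{rep} shows that all moments are bounded, so they converge as well.

\paragraph{e)} The lower bound in (2).\\
Put $t_*:=\lambda_*^{-1}\log(1/\delta)$. In the original time scale this is $(\frac12+o(1))\tau_n\log\log n$. Fix $\vv\in(0,1)$. We use the first eigenfunction as a distinguishing statistic, following Wilson \cite{Wi}.

By \eqref{rep}, the variance of $\<e_*,\cdot\>$ is at most $C\delta^2$ under $\mu$ and under every $P_t(z,\cdot)$. Take $\gamma:=\vv$ in c), and let $t$ be the first multiple of $T$ after $(1-\vv)t_*$. By \eqref{gap}, for one of the initial values $0$ and $\rho$, the mean of $\<e_*,X_t\>$ differs from its equilibrium value by at least $c\delta^{1-\vv^2}$. By Chebyshev's inequality, the total variation distance at time $t$ tends to $1$. Since $d_n$ is non-increasing, the case $c<\frac12$ follows.

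\paragraph{f)} The upper bound in (2).\\
Put $t_1:=\vv t_*$. We first prove that, for measurable $0\le F\le1$ and all $z,z'$,
\begin{equation}\label{TV}
 |P_{t_1+1}F(z)-P_{t_1+1}F(z')|\le C\delta^{-1}\big\|\,|z-z'|\,\big\|_H+C\|z-z'\|_1+C\delta .
\end{equation}

We begin with a crude bound, obtained by the coupling method of \cite{W07}. Let $X$ start from $z$. Let $X'$ start from $z'$, with the same noise and the additional drift $h_t:=\frac{r+1}{2(1-t)}(X_t-X'_t)$ on $[0,1)$. By \eqref{mon},
\[
 \frac{\d}{\d t}\,\frac{\|X_t-X_t'\|_H^2}{(1-t)^{r+1}}\le-c\|h_t\|_{r+1}^{r+1}.
\]
So $X_1=X'_1$ and $\int_0^1\|h_t\|_2^2\,\d t\le C\|z-z'\|_H^{4/(r+1)}$. By Girsanov's theorem and Pinsker's inequality,
\[
 |P_1F(z)-P_1F(z')|\le C\delta^{-1}\|z-z'\|_H^{2/(r+1)}.
\]
By \eqref{norms}, the right side is at most $C\delta$ if $\|z-z'\|_1\le\delta^{r+2}$. Mollify the function $z\mapsto\inf_{z'}\{P_1F(z')+\delta^{-r-2}\|z-z'\|_1\}$. This gives a $C^1$ function $G$ with values in $[0,1]$ which is $\delta^{-r-2}$-Lipschitz for $\|\cdot\|_1$ and satisfies $|G-P_1F|\le C\delta$.

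Next we bound the gradient of $P_tG$ by an approximate integration by parts, as in \cite{HM}. For $b\in(0,1]$ and $M>0$ put
\[
 \tilde S(t):=\sup_{z,y}\EE_{z,y}\Big[1_{\{\zeta>t\}}\exp\Big(-M\int_0^t1_{\{\alpha_u>b\}}\d u\Big)\Big].
\]
Use \eqref{ret1} at time $1$, and then Lemmas \ref{spread} and \ref{trap} with $T=2$. They give
\[
 \lim_{b\to0}\limsup_{n\to\infty}\sup_{z,y}\int_2^3\PP_{z,y}(\zeta>t,\ \alpha_t\le b)\,\d t=0 .
\]
So $\limsup_n\tilde S(3)$ is as small as we wish if $b$ is small and $M$ is large. Since $\tilde S$ is submultiplicative, we can fix $b$ and $M$, independent of $n$, such that $\tilde S(t_1)\le C\delta^{r+2}$ for large $n$.

For $w\ge0$, let $v$ and $\tilde v$ start from $w$ and solve
\[
 \partial_tv=L(av),\qquad \partial_t\tilde v=L(a\tilde v)-k,\qquad k:=M1_{\{a>b\}}\tilde v .
\]
Then $0\le\tilde v\le v$, and $\EE\|\tilde v_t\|_1\le\tilde S(t)\|w\|_1$ by the Feynman--Kac formula. By \eqref{energy}, $\int_0^\infty\|k_u\|_2^2\,\d u\le M^2b^{-1}\|w\|_H^2$. Moreover $v_t-\tilde v_t=\int_0^t\sum_yp(u,y;t,\cdot)k_u(y)\,\d u$. So \eqref{CO} shows that the derivative of $P_tG$ in the direction $w$ is
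\[
 \EE[\nabla G(X_t)\cdot v_t]=\delta^{-1}\EE\Big[G(X_t)\int_0^t\<k_u,\d W_u\>\Big]+\EE[\nabla G(X_t)\cdot\tilde v_t].
\]
At $t=t_1$ its absolute value is at most $C\delta^{-1}\|w\|_H+C\|w\|_1$, at every initial point. Apply this to $w=(z-z')^\pm$, whose $H$-norms are at most that of $|z-z'|$. This proves \eqref{TV}.

Finally, let $X,X'$ solve \eqref{X} with the same noise and arbitrary initial values. Put $\Xi:=|X-X'|$ and $t_2:=(1+\vv)t_*$. By \eqref{L1} with $\gamma$ small, $\EE\|\Xi_u\|_1\le C\delta^{1+\vv/2}$ for $u\ge t_2$. By \eqref{contr}, $\int_{t_2}^{t_2+1}\|\Xi_u\|_2\,\d u\le C$. For $p\in(1,2)$, \eqref{norms} and interpolation give $\|\Xi\|_H\le C_p\|\Xi\|_1^{2/p-1}\|\Xi\|_2^{2-2/p}$. Taking $p$ close to $1$ and using H\"older's inequality, we obtain
\[
 \int_{t_2}^{t_2+1}\EE\|\Xi_u\|_H\,\d u\le C\delta^{1+\vv/4}.
\]
Apply \eqref{TV} at $(X_u,X'_u)$ and average over $u\in[t_2,t_2+1]$. The total variation distance between the laws of $X_t$ and $X_t'$ is non-increasing in $t$. It is therefore at most $C\delta^{\vv/4}$ at time $(1+2\vv)t_*+2$, uniformly in the initial values. Integrating over $X_0'$ with respect to $\mu$ proves the case $c>\frac12$. \qed

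\end{document}
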